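# Companion forms and local indecomposability in weight three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg asked whether the Galois representation of a $p$-ordinary newform without complex multiplication is always indecomposable at $p$. Equivalently, such a form should have no overconvergent companion. We prove that there is a non-CM newform of weight three for which this holds at infinitely many primes, and in fact on a set of positive upper density. It is one of three explicit forms of level dividing $432$. The proof combines a residue pairing on the supersingular annuli with an interpolation determinant.

**Mathematics Subject Classification 2020.** 11F33, 11F80.

## Introduction

Let $f=\sum a_nq^n$ be a newform of weight $k\ge2$ and level $N$. Take a prime $p\nmid N$ and an embedding $\overline{\mathbf Q}\hookrightarrow\overline{\mathbf Q}_p$. Let $\rho_{f,p}$ be the restriction to $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ of the $p$-adic representation attached to $f$. If $f$ is *ordinary*, i.e. $a_p$ is a unit, then $\rho_{f,p}$ is reducible. If moreover $f$ has complex multiplication (CM), it is a direct sum of two characters.

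Greenberg asked whether CM forms are the only ones for which it splits (cf. [GV]). Coleman [C2] raised a parallel question about the operator $\theta=q\,(d/dq)$. The two are linked by the following result of Breuil and Emerton ([BE], Théorème 1.1.3; see also Bergdall [Ber]).

**Theorem.** *Let $f$ be ordinary at $p\geq 5$, and let $\alpha$ be the unit root of its Hecke polynomial at $p$. Then $\rho_{f,p}$ splits if and only if*
$$f(q)-\alpha f(q^p)=\theta^{k-1}G$$
*for an overconvergent form $G$ of weight $2-k$ and tame level $N$.*

Such a $G$ is called an *overconvergent companion* of $f$.

In weight two one can use abelian varieties, and Greenberg's question has been treated by Serre [Se], Emerton [E], Hida [H] and Zhao [Zh]. The results in higher weight concern one prime at a time. Ghate and Vatsal [GV] proved indecomposability for all but finitely many members of a non-CM Hida family, under hypotheses on the residual representation. Castella and Wang-Erickson [CW] proved it for forms congruent to a CM form, under a condition on class groups. For a given pair $(f,p)$ one may also try to exclude a companion (mod $p$) by computation, and apply Gross' criterion [G]. To our knowledge, it has remained open whether *any* non-CM newform of weight $k\ge3$ is locally indecomposable at infinitely many ordinary primes. We show here that such a form exists.

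Let $m\in\{3,6,12\}$, and consider the eta quotients
$$\eta(mz)^{9-j}\,\eta(3mz)^{j-3}\qquad(0<j<12,\ \ j/12\text{ has denominator }m).$$
We will see that they span a subspace of $S_3(\Gamma_1(3m^2))$ which is stable under $T_p$ for all $p\ge5$. The systems of eigenvalues occurring in it are those of one non-CM newform $g_m$ and of some of its quadratic twists. For $g_m$, neither ordinariness at $p\ge5$ nor the splitting of $\rho_{g_m,p}$ depends on the embedding.

**Theorem 1.** *Let $\mathcal P$ be the set of primes $p\ge5$ such that $g_3,g_6,g_{12}$ are ordinary at $p$ and at least one $\rho_{g_m,p}$ is indecomposable. Then $\mathcal P$ has positive lower natural density, and*
$$\liminf_{Y\to\infty}\ \frac1{\log Y}\sum_{p\in\mathcal P,\ p\le Y}\frac{\log p}{p}>\frac1{25}.$$

**Theorem 2.** *There are a non-CM newform $f$ of weight three and level dividing $432$, and a set of primes of upper natural density greater than $1/75$, such that for each $p$ in this set and each embedding $\overline{\mathbf Q}\hookrightarrow\overline{\mathbf Q}_p$:*

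i) *$f$ is ordinary at $p$;*

ii) *$\rho_{f,p}$ is indecomposable;*

iii) *$f$ has no overconvergent companion.*

These results are unconditional. They do not answer Greenberg's question in general, and the proof does not tell which of the three forms may serve as $f$.

The idea is as follows. After rescaling $z$, our eta quotients lie in a one-parameter family $f_x$. The classes of the $f_x$ modulo the image of $\theta^2$ satisfy a recurrence of order two in $x$, and the holomorphic cusp forms single out a rational solution $u(x)$. If all three newforms have companions at $p$, then a residue pairing expresses $u$ in terms of a $p$-adic analytic function. This forces strong congruences between its values. If it happened for almost all $p$, a certain non-zero determinant would violate the product formula.

A pairing which detects companions in characteristic $p$ was constructed by Ulmer [U], and residues on supersingular annuli were used by Coleman [C2]. The analytic dependence on $x$ is an instance of the Boyarsky principle of Dwork [D]; we prove the integral form that we need. The idea of testing a condition at many primes against one determinant is that of Matsusaka [M]. It was used by Bachmann [Ba] and Ogarko [O] for Wieferich and Wolstenholme primes. Our determinant differs from theirs and is an interpolation determinant in the sense of Laurent [L].

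Section 1 introduces the three newforms and the recurrence. Section 2 studies the residue pairing, and its outcome is Proposition (2.4.1). In Section 3 we estimate the determinant and deduce Theorems 1 and 2.

## §1. Preliminaries on eta quotients

**1.1. Notation.** We write $q^x=e^{2\pi ixz}$, and $\langle x\rangle$ for the fractional part of $x$. Set
$$\tau:=\frac{\eta(3z)}{\eta(z)},\qquad t:=\tau^{12},\qquad f_x:=\tau^{12x}\,\frac{\eta(z)^9}{\eta(3z)^3}\quad\left(x\in\tfrac1{12}\mathbf Z\right).\tag{1.1.1}$$
We also write $t^x$ for $\tau^{12x}$. The function $t$ is a coordinate on $X_0(3)$, with its zero at the cusp $\infty$ and its pole at the cusp $0$. Thus $\tau$ transforms under $\Gamma_0(3)$ by a character $\nu$ with $\nu^{12}=1$.

The form $f_x$ has weight three and multiplier $\chi_{-3}\nu^{12x}$ on $\Gamma_0(3)$. It has no zero on the upper half plane, and it lies in $q^x(1+q\mathbf Z[[q]])$. In the local parameters of $X_0(3)$,
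$$\mathrm{ord}_\infty f_x=x,\qquad \mathrm{ord}_0f_x=1-x.\tag{1.1.2}$$

Put
$$\Xi:=\tfrac1{12}\{1,2,4,5,7,8,10,11\},\qquad \mathcal L:=\Xi+\mathbf Z.\tag{1.1.3}$$
For $m\in\{3,6,12\}$, let $\mathcal S_m$ be the span of the $f_\xi$ with $\xi\in\Xi$ of denominator $m$. By the usual criterion for eta quotients, the substitution $z\mapsto mz$ embeds $\mathcal S_m$ in $S_3(\Gamma_0(3m^2),\epsilon_m)$, where $\epsilon_3=\epsilon_6=\chi_{-3}$ and $\epsilon_{12}=\chi_{-4}$. We apply Hecke operators through this embedding.

The substitution $z\mapsto12z$ makes $\tau$ and all $f_x$ modular for $\Gamma_1(432)$. We use it to regard them as meromorphic forms on
$$X:=X_1(432),$$
with poles only at the cusps. The corresponding covering $X\to X_0(3)$ has degree $\delta=2^63^5$.

**1.2. The three newforms.** Statements of the following kind are classical (cf. Köhler [Kö]).

**Lemma (1.2.1).** *For a prime $p\ge5$ and $\xi\in\Xi$, we have $T_pf_\xi=c_p(\xi)f_{\langle p\xi\rangle}$ with $c_p(\xi)\in\mathbf Z$.*

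*Proof.* Let $\gamma=\begin{pmatrix}a&b\\pc&d\end{pmatrix}\in\Gamma_0(3p)$ and $\gamma'=\begin{pmatrix}a&pb\\c&d\end{pmatrix}$, so that $\gamma\,\mathrm{diag}(1,p)=\mathrm{diag}(1,p)\,\gamma'$. On modular functions of level prime to $p$, the matrix $\mathrm{diag}(1,p)$ acts through the automorphism $\zeta\mapsto\zeta^p$ of the Fourier coefficients ([Sh], 6.2). It fixes $\tau$, and hence $\nu(\gamma')=\nu(\gamma)^p$. It follows that $f_\xi(pz)$ has multiplier $\chi_{-3}\nu^{12p\xi}$ on $\Gamma_0(3p)$.

Take its trace to $\Gamma_0(3)$ with respect to this multiplier. The coset representatives may be chosen congruent to the identity modulo a high power of $6$, so the trace is a non-zero constant multiple of $T_pf_\xi$. Therefore $T_pf_\xi/f_{\langle p\xi\rangle}$ is a function on $X_0(3)$. It is holomorphic away from the cusps, and has order $>-1$ at both cusps by (1.1.2). So it is constant, and the $q$-expansions show that the constant is an integer. $\square$

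The $T_p$ $(p\ge5)$ are simultaneously diagonalizable on $\mathcal S_m$. Choose a common eigenvector $g=\sum c_\xi f_\xi$ with $c_{1/m}\ne0$. We let $g_m$ be the newform with the same eigenvalues $a_p$. Its level divides $3m^2$.

**Proposition (1.2.2).**

i) *We have $a_p^2\in\mathbf Z$ for $p\ge5$. The space $\mathcal S_m$ has a basis of eigenvectors with eigenvalues $\psi(p)a_p$, where $\psi$ runs over the characters of $(\mathbf Z/m\mathbf Z)^\times$.*

ii) *The form $g_m$ has no complex multiplication.*

iii) *The primes at which $g_m$ is not ordinary have natural density zero.*

*Proof.* Since $p^2\equiv1\pmod{12}$, the operator $T_p^2$ multiplies $f_{1/m}$ by an integer, and this integer is $a_p^2$. Write $f_{1/m}(mz)=\sum b(n)q^n$. Then $a_p^2=b(p^2)+\epsilon_m(p)p^2$, and $a_p=b(p)$ if $p\equiv1\pmod m$. We have
$$\begin{aligned}
f_{1/3}(3z)&=q-5q^4+5q^7+9q^{10}-10q^{13}-11q^{16}-16q^{19}+45q^{22}+16q^{25}+\cdots,\\
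f_{1/6}(6z)&=q-7q^7+14q^{13}+8q^{19}-56q^{25}+\cdots,\\
f_{1/12}(12z)&=q-8q^{13}+20q^{25}+2q^{37}-86q^{49}+\cdots.
\end{aligned}$$
So $(a_5^2,a_7^2,a_{13})$ equals $(-9,25,-10)$, $(-81,49,14)$, $(45,-135,-8)$ for $m=3,6,12$, respectively.

By (1.2.1), $\sum\psi(m\xi)c_\xi f_\xi$ is an eigenvector with eigenvalues $\psi(p)a_p$. These systems are distinct, because $a_5a_7\ne0$ and $5,7$ generate $(\mathbf Z/m\mathbf Z)^\times$. This proves i).

A field of complex multiplication would be unramified outside $6$, hence one of $\mathbf Q(\sqrt{-1})$, $\mathbf Q(\sqrt{-2})$, $\mathbf Q(\sqrt{-3})$, $\mathbf Q(\sqrt{-6})$. The primes $7,5,5,13$ are inert in these fields, respectively, while $a_5a_7a_{13}\neq0$. This proves ii).

Let $p\ge5$ be non-ordinary and unramified in the coefficient field. Then $p\mid a_p^2$, so every prime above $p$ divides $a_p$, and so $p^2\mid a_p^2$. By Deligne's bound, $|a_p/p|^2\in\{0,1,2,3,4\}$. But $|a_p/p|$ is equidistributed for a measure without atoms, by the Sato–Tate theorem for non-CM newforms ([BGHT], Theorem B). This proves iii). $\square$

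The characters $\psi$ take values in $\{\pm1\}$. Since $\mathcal S_m$ has a rational basis, every Galois conjugate of $g_m$ is one of the twists in i). This gives the independence of the embedding asserted in the introduction.

**1.3. A recurrence.** The form $h_x:=t^{x-1}\theta t/f_0$ has weight $-1$ and the same multiplier as $f_x$.

**Lemma (1.3.1).** *We have*
$$\theta^2h_x=x^2f_x+(54x^2+54x+21)f_{x+1}+729(x+1)^2f_{x+2}.$$

*Proof.* By Bol's identity, $\theta^2$ intertwines the actions of $SL_2(\mathbf R)$ in weights $-1$ and $3$. So $\theta^2h_x/f_x$ is a function on $X_0(3)$. Its only pole is at $0$, and has order at most two since $\mathrm{ord}_0h_x=-x-1$. It is thus a polynomial in $t$ of degree at most two. Its coefficients are read off from
$$\begin{aligned}f_x&=q^x\big(1+(12x-9)q+(72x^2-90x+27)q^2+\cdots\big),\\ h_x&=q^x\big(1+(12x+21)q+(72x^2+270x+198)q^2+\cdots\big).\qquad\square\end{aligned}$$

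Let $u:\mathcal L\to\mathbf Q$ be the solution of
$$x^2\big(u(x+1)-u(x)\big)-(x-1)^2\big(u(x)-u(x-1)\big)=-\tfrac29u(x)\tag{1.3.2}$$
with $u(\xi)=0$ and $u(\xi+1)=\xi^{-2}$ for $\xi\in\Xi$. For integral $x$, recurrences of this type and their modular interpretation are familiar from Beukers [Beu] and Zagier [Za].

Put $w(x):=x^2(u(x+1)-u(x))$ and $\mathbf v(x):={}^t(u(x),w(x))$. Then
$$\mathbf v(x+1)=A(x)\mathbf v(x),\qquad A(x):=\begin{pmatrix}1&x^{-2}\\-\frac29&1-\frac29x^{-2}\end{pmatrix},\qquad\mathbf v(\xi)=\begin{pmatrix}0\\1\end{pmatrix}.\tag{1.3.3}$$
Note that $\det A(x)=1$. The recurrence is invariant under $x\mapsto1-x$, and $u(\xi-1)=-(\xi-1)^{-2}$. Hence
$$u(1-x)=-u(x),\qquad w(-x)=w(x).\tag{1.3.4}$$

The residue of a form $H$ of weight two will mean that of the differential $H\,dq/q$. For $x\in\mathcal L$, neither $f_x$ nor $h_x$ has a constant term at any cusp, since $x\notin\mathbf Z$. At a cusp, we write $\theta^{-2}f_x$ for the formal primitive without constant term. With $\xi=\langle x\rangle$, set
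$$B(x):=\sum_{P\text{ cusp of }X}\mathrm{Res}_P\big(\theta^{-2}f_x\cdot f_{1-\xi}\big).\tag{1.3.5}$$

**Lemma (1.3.6).** *We have $u(x)=-\delta^{-1}(-27)^{x-\xi+1}B(x)$.*

*Proof.* By (1.3.1) and the residue theorem for $h_xf_{1-\xi}$, the right hand side satisfies (1.3.2). For $x\le\xi$, the cusps above $0$ contribute nothing to $B(x)$. So $B(x)$ is $\delta$ times the constant term of the $q$-series $\theta^{-2}f_x\cdot f_{1-\xi}$. In particular $B(\xi)=0$ and $B(\xi-1)=\delta(\xi-1)^{-2}$, and the two sides agree at $\xi$ and $\xi-1$. $\square$

**Corollary (1.3.7).** *Let $x\in\mathcal L$.*

i) *For a prime $p\ne3$, we have $\mathrm{ord}_p\,u(x)\ge-2\lfloor\log(12|x|)/\log p\rfloor$.*

ii) *There is an absolute constant $C$ such that $|u(x)|_v,\,|w(x)|_v\le(|x|+2)^C$ for every place $v$ of $\mathbf Q$.*

*Proof.* For $x<0$, the constant term above is an integral linear combination of the $r^{-2}$ with $r\in\mathcal L$ and $|r|\le|x|$. With (1.3.4), this gives i), and also ii) at the finite places other than $3$.

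At the two remaining places we may assume that $x>0$. As $3x$ is a $3$-adic unit, (1.3.3) shows inductively that $u(x)$ and $9w(x)$ lie in $\mathbf Z_3$. It also shows that the real number $|u(x)|+|w(x)|/x$ grows by a factor at most $1+O(1/x)$ at each step. $\square$

## §2. The residue pairing

**2.1. Supersingular discs.** In this section $p>30$ is a prime. Let $\mathcal O$ be the ring of integers of $\mathbf C_p$, with $\mathrm{ord}\,p=1$. We use the smooth model of $X$ over $\mathbf Z_p$ which classifies elliptic curves with an embedding of $\boldsymbol\mu_{432}$. By the $q$-expansion principle, $\tau^{\pm1}$ and all $f_x$ are integral away from the cusps.

On each supersingular residue disc $\mathbb D$, choose an integral generator $e$ of $\underline\omega$. The Hasse invariant has simple zeros, so $s:=E_{p-1}/e^{p-1}$ is a parameter on $\mathbb D$. An overconvergent form is defined on the complement of closed subdiscs of these discs. We recall three standard facts.

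(a) The operator $\theta^2:\underline\omega^{-1}\to\underline\omega^3$ is obtained from the Gauss–Manin connection and the Kodaira–Spencer isomorphism ([C2], §4). Both are integral. So $e^2$ corresponds to $ds$ times a unit of $\mathcal O[[s]]$, and
$$\theta^2(\phi\,e^{-1})=(\beta_2\phi''+\beta_1\phi'+\beta_0\phi)\,e^3,\qquad\beta_i\in\mathcal O[[s]],\quad\beta_2\in\mathcal O[[s]]^\times.\tag{2.1.1}$$
The connection has a basis of horizontal sections on $\mathbb D$. Hence, if $f$ is analytic on $\mathbb D$, every formal solution of $\theta^2G=f$ at $s=0$ converges on $\mathbb D$.

(b) Suppose that a differential is defined outside closed subdiscs of the $\mathbb D$, with poles only at cusps. Let $\mathrm{Res}_{\mathbb D}$ be the coefficient of $ds/s$ in its Laurent expansion near the boundary of $\mathbb D$. Then the sum of all $\mathrm{Res}_{\mathbb D}$ and of all residues at the cusps is zero ([C1], §4).

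(c) Let $\mathcal E$ be the elliptic curve at a point with $\mathrm{ord}\,s=h<p/(p+1)$. It has a canonical subgroup $H$, which is congruent to the kernel of Frobenius modulo $p^{1-h}$. Let $\check\pi:\mathcal E/H\to\mathcal E$ be dual to the quotient map. The operator $V:f(q)\mapsto f(q^p)$ is given by $(Vf)(\mathcal E,e)=f(\mathcal E/H,\check\pi^*e)$, the level structure being transported by $\check\pi$ ([Ka], 3.1–3.3).

Modulo $p^{1-h}$, the isogeny $\check\pi$ is the Verschiebung, which acts on differentials through the Hasse invariant. Therefore, at the points with $0<h\le1/3$,
$$\mathrm{ord}\,(V\tau/\tau^p-1)\ge1-h,\qquad\mathrm{ord}\,(Vf_1/e^3)\ge-3h.\tag{2.1.2}$$

If $G_1$ and $G_2$ have weight $-1$, then $G_1\theta G_2-G_2\theta G_1$ is a function, whose differential corresponds to $G_1\theta^2G_2-G_2\theta^2G_1$. So on an annulus or at a cusp we have
$$\mathrm{Res}\,(G_1\theta^2G_2)=\mathrm{Res}\,(G_2\theta^2G_1).\tag{2.1.3}$$

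**Definition (2.1.4).** On $\mathbb D$, let $\theta^{-2}f_x$ be the solution of $\theta^2G=f_x$ which vanishes to order at least two at $s=0$. For an overconvergent form $g$ of weight three, we set
$$(f_x,g):=\sum_{\mathbb D}\mathrm{Res}_{\mathbb D}\big(\theta^{-2}f_x\cdot g\big).$$

**2.2. Relation with companion forms.** We call a prime $p>30$ *exceptional* if $g_3,g_6,g_{12}$ are ordinary at $p$ and all three $\rho_{g_m,p}$ split.

**Proposition (2.2.1).** *Let $p$ be exceptional and $y\in\Xi$. There is a unit $\kappa\in\mathcal O^\times$ such that*
$$(f_x,Vf_{1-y})=\kappa B(x)$$
*for all $x=py-c$ with $c\in\{0,\dots,p-1\}$.*

*Proof.* Let $m$ be the denominator of $y$. Let $g$ be one of the eigenvectors in (1.2.2), i), with unit root $\alpha(g)$. As a form on $X$, it is a linear combination of images of a newform under degeneracy maps of degree prime to $p$. This newform is a twist of $g_m$ by a character unramified at $p$, so it is ordinary and locally split. The theorem of Breuil and Emerton gives
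$$Vg\equiv\alpha(g)^{-1}g=\big(\alpha(g)a_p(g)\big)^{-1}T_pg$$
modulo the image under $\theta^2$ of the overconvergent forms of weight $-1$ on $X$.

Twisting changes $\alpha(g)$ and $a_p(g)$ by the same sign. So the unit $\alpha(g)a_p(g)$ does not depend on $g$, and $V$ is congruent to a unit multiple of $T_p$ on all of $\mathcal S_m$. Put $\xi=\langle py\rangle$. The integer $c_p(1-y)$ is prime to $p$, because $c_p(1-y)c_p(1-\xi)=a_p^2$. We obtain
$$Vf_{1-y}=\kappa f_{1-\xi}+\theta^2G$$
with $\kappa\in\mathcal O^\times$ and $G$ overconvergent.

As $f_{1-\xi}$ is analytic on each $\mathbb D$, we have $(f_x,f_{1-\xi})=0$. By (2.1.3) and (b),
$$(f_x,Vf_{1-y})=\sum_{\mathbb D}\mathrm{Res}_{\mathbb D}(f_xG)=-\sum_P\mathrm{Res}_P(f_xG)=\kappa B(x)-\sum_P\mathrm{Res}_P\big(\theta^{-2}f_x\cdot Vf_{1-y}\big).$$
Division by the canonical subgroup raises the Tate parameter to the $p$-th power, and does not change the image of a cusp in $X_0(3)$. In the normalization of (1.1.2), the last product thus has order $x+p(1-y)=p-c>0$ at the cusps above $\infty$. At the cusps above $0$ it has order $1-x+py=1+c>0$. So all its residues vanish. $\square$

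**2.3. Dependence on the exponent.** The next result holds whether or not $p$ is exceptional.

**Proposition (2.3.1).** *For each integer $c$ there is a polynomial $R_c\in\mathcal O[T]$ such that*
$$(f_{py-c},Vf_{1-y})\equiv R_c(py)\pmod{p^8}\qquad\text{for all }y\in\Xi.$$

*Proof.* It suffices to treat the residue at one disc. Write $\theta^{-2}f_x=t^x\Phi(x,s)e^{-1}$. Since $t\in\mathcal O[[s]]^\times$, (2.1.1) shows that $\Phi$ satisfies a monic inhomogeneous differential equation of order two in $s$. Its coefficients and its right hand side lie in $\mathcal O[[s]][x]$. Repeated differentiation gives
$$\Phi(x,s)=\sum_{n\ge2}\Phi_n(x)\frac{s^n}{n!},\qquad\Phi_n\in\mathcal O[x].$$

By (2.1.2), the function $\lambda:=12\log(V\tau/\tau^p)$ is analytic on $0<\mathrm{ord}\,s\le1/3$, and $\mathrm{ord}\,\lambda\ge1-\mathrm{ord}\,s$ there. For $x=py-c$ we have
$$t^x\,Vf_{1-y}=t^{-c}\,Vf_1\cdot\exp(-y\lambda)=\sum_{i\ge0}\frac{(-py)^i}{i!}\;t^{-c}\,Vf_1\cdot(\lambda/p)^i .$$

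Let $b_{i,n}$ be the coefficient of $s^{-n-1}ds$ in the differential attached to $e^{-1}t^{-c}\,Vf_1\cdot(\lambda/p)^i$. It does not depend on $y$. On the circle $\mathrm{ord}\,s=h$, the coefficient of $ds$ in this differential has valuation at least $-(i+3)h$. Cauchy's inequality gives $\mathrm{ord}\,b_{i,n}\ge(n-i-2)h$. Letting $h\to0$, and also taking $h=1/3$, we get
$$\mathrm{ord}\,b_{i,n}\ge\max\{0,(n-i-2)/3\}.$$

The residue in question is
$$\sum_{i,n}\frac{b_{i,n}}{i!\,n!}\,(-py)^i\,\Phi_n(py-c).$$
The terms with $i+n<p$ form a polynomial in $py$ with coefficients in $\mathcal O$. Every other term has valuation at least
$$\frac{i+n-2}3-\frac{i+n}{p-1}\ge\frac{3p}{10}-\frac23>8.\qquad\square$$

**2.4. The solution on a residue class.** Every $x\in\mathcal L$ can be written uniquely as $x=py-c$ with $c\in\{0,\dots,p-1\}$ and $y\in\mathcal L$. We call $x$ *inner* if $y\in\Xi$, and *outer* otherwise. For each $c$ there are eight inner points.

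**Proposition (2.4.1).** *Fix $c\in\{0,\dots,p-1\}$ and let $x=py-c\in\mathcal L$.*

i) *If $x$ is inner, then $\mathbf v(x)\in\mathcal O^2$.*

ii) *There is $P_c\in\mathcal O[[T]]^2$, independent of $y$, such that $\mathbf v(x)\in p^{-2}\mathcal O\cdot P_c(py)+\mathcal O^2$ whenever $12(|x|+p)<p^2$.*

iii) *If $p$ is exceptional, there is $Q_c\in\mathcal O[[T]]^2$, independent of $y$, such that $\mathbf v(x)\in\mathcal O\cdot Q_c(py)+p^8\mathcal O^2$ whenever $x$ is inner.*

*Proof.* The values of $\mathbf v$ on the block $\{py-p+1,\dots,py\}$ are related by the matrices $A(T-j)$, $1\le j\le p-1$, evaluated at $T=py$. These matrices belong to $SL_2(\mathbf Z_p[[T]])$. It is therefore enough to obtain each assertion at one position in the block.

If $y\in\Xi$, the block contains $\langle py\rangle$, where $\mathbf v={}^t(0,1)$. This proves i).

For ii), let $x_0=py-p$. By (1.3.7), i), both $u(x_0)$ and $u(x_0+1)$ lie in $p^{-2}\mathcal O$. Since $p$ divides $x_0$, we get $w(x_0)\in\mathcal O$. The assertion follows from
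$$\mathbf v(x_0+1)=u(x_0+1)\cdot{}^t(1,-\tfrac29)+{}^t(0,w(x_0)).$$

For iii), we combine (1.3.6), (2.2.1) and (2.3.1). They give a unit $\kappa'$, depending on $y$, such that
$$u(py-1)\equiv\kappa'R_1(py),\qquad u(py)\equiv-27\kappa'R_0(py)\pmod{p^8}.$$
So we may take $Q_1={}^t\big(R_1,\,-(T-1)^2(27R_0+R_1)\big)$. $\square$

## §3. Primes without companion forms

**3.1. An interpolation determinant.** Let $n\ge2$ be an integer and $d:=8n-5$. The set $\mathcal L_n:=\mathcal L\cap[-n,n]$ has $16n$ elements. To $x\in\mathcal L$ we attach the row
$$\mathbf r(x):=\big(x^iu(x),\ x^iw(x)\big)_{0\le i<d}\in\mathbf Q^{2d}.$$
The argument for the following lemma is of a standard type; compare [O], Lemma 3.

**Lemma (3.1.1).** *The rows $\mathbf r(x)$, $x\in\mathcal L_n$, span $\mathbf Q^{2d}$.*

*Proof.* Otherwise there is a non-zero row $U(x)$ of two polynomials of degree $<d$ with $U(x)\mathbf v(x)=0$ on $\mathcal L_n$. Multiply the determinant of the two rows $U(x)$ and $U(x+1)A(x)$ by $x^2$. The result is a polynomial of degree at most $2d=16n-10$. Since $\mathbf v(x)\ne0$, it vanishes at the $16n-8$ points with $x,x+1\in\mathcal L_n$. So it is zero.

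Let $\pi={}^t(\pi_1,\pi_2)$ be a pair of coprime polynomials with $U\pi=0$. Then $A(x)\pi(x)=\mu(x)\pi(x+1)$ for some $\mu\in\mathbf Q(x)^\times$. As $A(x)\in SL_2$ for $x\ne0$, the function $\mu$ has no finite zero or pole other than $0$. It is thus a monomial. The first coordinate gives $\pi_2(x)=x^2(\mu(x)\pi_1(x+1)-\pi_1(x))$, so $\pi_1\ne0$. The second then gives
$$x^2\mu(x)\pi_1(x+1)+\frac{(x-1)^2\pi_1(x-1)}{\mu(x-1)}=\Big(x^2+(x-1)^2-\frac29\Big)\pi_1(x).$$
Dividing by $x^2\pi_1(x)$ and letting $x\to\infty$, we find that $\mu=1$. So $\pi_1$ is a polynomial solution of (1.3.2). Its degree $l$ satisfies $l(l+1)=-2/9$, which is impossible. $\square$

We can therefore delete ten points from $\mathcal L_n$ and obtain a set $S$ with $\det(\mathbf r(x))_{x\in S}\ne0$. Write $\Delta(S)$ for the Vandermonde product of $S$, and put
$$Z_n:=\frac{\big(\det(\mathbf r(x))_{x\in S}\big)^2}{\Delta(S)}\in\mathbf Q^\times.\tag{3.1.2}$$

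**Lemma (3.1.3).** *There is an absolute constant $C'$ such that $\log|Z_n|_v\le C'n\log n$ for every place $v$ of $\mathbf Q$.*

*Proof.* By Laplace expansion, the determinant is a sum of terms
$$\pm\Delta(S_1)\Delta(S_2)\prod_{x\in S_1}u(x)\prod_{x\in S_2}w(x),$$
over the partitions of $S$ into two sets of size $d$. Cauchy's formula gives
$$\frac{\Delta(S_1)^2\Delta(S_2)^2}{\Delta(S)}=\pm\det\Big(\frac1{x_1-x_2}\Big)_{x_1\in S_1,\,x_2\in S_2}.$$
The entries on the right have absolute value at most $24n$ at every place. We conclude by (1.3.7), ii). $\square$

**3.2. The estimate at a large prime.** Define a non-decreasing function $\varphi$ by
$$\varphi(\sigma):=\begin{cases}\sigma+\sigma^2/4&(\sigma\ge-2),\\-1&(\sigma\le-2).\end{cases}$$
For integers $a,b\ge0$, set
$$E(a,b):=\varphi(a-b)-\tfrac54(a+b),\qquad E'(a,b):=\big\lfloor\max\{a-b,0\}^2/4\big\rfloor.\tag{3.2.1}$$

**Proposition (3.2.2).** *Let $p>30$ and fix $c\in\{0,\dots,p-1\}$. Take $M=a+b$ points $x=py-c$ of $\mathcal L$ with $12(|x|+p)<p^2$, of which $a$ are inner and $b$ are outer. Then every $M\times M$ minor of the corresponding rows $\mathbf r(x)$ has valuation at least*
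$$\frac{M(M-1)}4+E(a,b)-E'(a,b).$$
*If $p$ is exceptional, the term $E'(a,b)$ may be omitted.*

*Proof.* Write $\big((T-c)^i\big)_{0\le i<d}=\mathbf x(T)=\sum_j\mathbf x_jT^j$, so that $\mathbf r(x)=\mathbf x(py)\otimes\mathbf v(x)$. The module $W_j:=\sum_{i\le j}\mathbf x_i\otimes\mathcal O^2$ has rank at most $2(j+1)$. It contains the coefficient $\mathbf p_j$ of $T^j$ in $\mathbf x\otimes P_c$. For exceptional $p$, it also contains the coefficient $\mathbf q_j$ of $T^j$ in $\mathbf x\otimes Q_c$.

By (2.4.1), each row is a convergent sum of terms to which we assign a *level* $j\ge0$. A term of level $j$ either lies in $p^jW_j$, or is a *polar* term lying in $p^{j-2}\mathcal O\mathbf p_j$. Polar terms occur only in outer rows. If $p$ is exceptional, we can arrange that the terms of level $j<8$ of an inner row lie in $p^j\mathcal O\mathbf q_j$.

Expand the minor by multilinearity. We need only consider a choice of one term from each row for which the chosen terms are linearly independent. Let $k\le b$ be the number of polar terms chosen. For each $j\ge1$, independence implies:

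- at most $2j$ chosen terms have level $<j$;
- at most $j$ polar terms have level $<j$;
- if $p$ is exceptional, at most $j$ terms from inner rows have level $<j$. (For $j>8$ this holds because $a\le8$.)

Put $K=\max\{k,a\}$ if $p$ is exceptional, and $K=k$ otherwise. The sum of the levels is at least
$$\sum_{j\ge1}\max\{M-2j,\ K-j,\ 0\}=\frac{M(M-1)}4+\frac{J^2-M}4.$$
Here $J=2K-M$ if $2K\ge M$; otherwise $J\in\{0,1\}$ has the parity of $M$. The polar terms lower the valuation by $2k$.

Put $\sigma=a-b$ and $\sigma'=M-2k\ge\sigma$. The contribution of our choice has valuation at least
$$\frac{M(M-1)}4-\frac{5M}4+\sigma'+\frac{J^2}4.$$
It remains to bound $\sigma'+J^2/4$ from below.

- If $\sigma'<0$, then $J=-\sigma'$, and $\sigma'+J^2/4\ge\varphi(\sigma')\ge\varphi(\sigma)$.
- If $\sigma\le0\le\sigma'$, then $\sigma'+J^2/4\ge0\ge\varphi(\sigma)$.
- If $\sigma>0$ and $p$ is exceptional, then $J=\sigma$, and again $\sigma'+J^2/4\ge\varphi(\sigma)$.
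- If $\sigma>0$ and $p$ is arbitrary, then $J\equiv\sigma\pmod 2$ gives $\sigma'+J^2/4\ge\varphi(\sigma)-\lfloor\sigma^2/4\rfloor$. $\square$

**3.3. A numerical inequality.** For $0\le\gamma\le1$ and $r>0$, let $a$ and $b$ be the numbers of points of $\Xi$ and of $\mathcal L\setminus\Xi$, respectively, in the window $[\gamma-r,\gamma+r]$. Let $\overline E(r)$ and $\overline E{}'(r)$ be the integrals of $E(a,b)$ and $E'(a,b)$ over $0\le\gamma\le1$. They are continuous in $r$.

For $r<1/24$ the window contains at most one point, which then lies in $\Xi$. So both functions vanish there. For $r\ge1$ we have $b\ge8\ge a$, so that $\overline E{}'(r)=0$ and $\overline E(r)=O(r)$. We can thus define
$$I:=\int_0^\infty\overline E(r)\frac{dr}{r^3},\qquad I':=\int_0^\infty\overline E{}'(r)\frac{dr}{r^3}.\tag{3.3.1}$$

**Lemma (3.3.2).** *We have $I>7$ and $0<I'<175$.*

*Proof.* Let $n_1<n_2<\cdots$ be the positive integers prime to $3$, so that $12\,\Xi=\{n_1,\dots,n_8\}$. We will use the four sums
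$$\begin{aligned}
\Sigma_0&:=\sum_{i\le8}\frac1{n_i}=2.4087\ldots,&\Sigma_1&:=\sum_{j<i\le8}\frac1{n_i-n_j}=10.0496\ldots,\\
\Sigma_2&:=\sum_{j<i\le8}\frac1{n_i+n_j}=2.8409\ldots,\qquad&\Sigma_3&:=\sum_{i\le8}\ \sum_{j\le10-i}\frac1{12+n_i+n_j}=2.1055\ldots.
\end{aligned}$$

Fix $\gamma\notin\frac1{24}\mathbf Z$ and let $r$ increase. The points $y\in\mathcal L$ enter the window one at a time. Each contributes to $\int E\,dr/r^3$ the jump of $E$ divided by $2(y-\gamma)^2$. By the symmetry $(y,\gamma)\mapsto(1-y,1-\gamma)$, we may restrict to $y>\gamma$ and double the result. In the variable $\ell=24(y-\gamma)$ this gives
$$\frac I{24}=\sum_{y\in\mathcal L,\ y>0}\ \int_{\max\{0,\,24y-24\}}^{24y}(\text{jump of }E\text{ at }y)\,\frac{d\ell}{\ell^2}.$$
Below, $\sigma$ is the value of $a-b$ just before $y$ enters. It is computed from the points of $12\mathcal L$ in the interval $(12y-\ell,12y)$.

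*The points $12y=n_i$, $i\le8$.* Here $0<\ell<2n_i$. For each $j<i$, the number $\sigma$ rises by one at $\ell=n_i-n_j$ and falls by one at $\ell=n_i+n_j$. Thus $\sigma\ge0$, and the jump is $\sigma/2$. These points contribute $(\Sigma_1-\Sigma_2)/2$.

*The points $12y=12+n_i$, $i\ge1$.* Here $2n_i<\ell<24+2n_i$. The jump is $-\frac54-\varphi_1(\sigma)$, where
$$\varphi_1(\sigma):=\varphi(\sigma)-\varphi(\sigma-1)=\max\{(2\sigma+3)/4,\ 0\}.$$
Since $n_{i+8}=n_i+12$, the contributions of $-\frac54$ telescope to $-\frac58\Sigma_0$.

For $i\le8$, the number $\sigma$ starts at $1$. It rises by one at $\ell=n_i+n_j$ for $i<j\le8$, and then falls by one at each $\ell=12+n_i+n_j$, $j\geq1$. So $\varphi_1(\sigma)$ starts at $\frac54$ and gains $\frac12$ at each rise. It loses $\frac12$ at the falls with $j\le10-i$. It loses its last $\frac14$ at $j=11-i$, which is at $\ell=27$.

This takes place within the range of integration, except that for $i=1$ the range stops at $26$. The missing part is the value $\frac14$ on $26<\ell<27$. For $i\ge9$, the number $\sigma$ starts at $17-2i$ and decreases. So $\varphi_1(\sigma)=0$, apart from the value $\frac14$ on $26<\ell<27$ when $i=9$. This supplies exactly the missing part. The integrals of $\varphi_1(\sigma)$ therefore add up to
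$$\tfrac58\Sigma_0+\tfrac12\Sigma_2-\tfrac12\Sigma_3-\tfrac2{27}.$$
Altogether,
$$\frac I{24}=\frac12\Sigma_1-\Sigma_2-\frac54\Sigma_0+\frac12\Sigma_3+\frac2{27}>0.299,$$
and hence $I>7$.

The jump of $E'$ is $\lfloor(\sigma+1)/2\rfloor\le\sigma$ at a point of $\Xi$, and is at most zero at the other points. The same computation gives $I'\le24(\Sigma_1-\Sigma_2)<175$. Clearly $I'>0$. $\square$

**3.4. Proof of the main theorems.** Let $\mathcal N$ be the set of primes which are not exceptional.

**Theorem (3.4.1).** *We have*
$$\liminf_{n\to\infty}\ \frac1{n^2}\sum_{p\in\mathcal N}p\,\overline E{}'(n/p)\log p\ \ge\ I.$$

*Proof.* Fix $0<\varepsilon<1$, and let $n$ be large in terms of $\varepsilon$. By the product formula and (3.1.3),
$$\sum_p\mathrm{ord}_p(Z_n)\log p=\log|Z_n|\le C'n\log n.\tag{3.4.2}$$
We divide the primes into three ranges.

For $p\le\varepsilon n$, each term is at least $-C'n\log n$ by (3.1.3). The total is at least $-2C'\varepsilon n^2$.

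For $p>24n$, the rows are $p$-integral by (1.3.7), i), and $\Delta(S)$ is a $p$-adic unit. These terms are non-negative.

Now let $\varepsilon n<p\le24n$. We may assume that $p>30$, $12(n+p)<p^2$ and $24n<p^2$. Suppose that $S$ has $a_c$ inner and $b_c$ outer points of the form $py-c$, and put $M_c=a_c+b_c$. Then
$$\mathrm{ord}_p\,\Delta(S)=\sum_{c=0}^{p-1}\frac{M_c(M_c-1)}2.$$
Expand the determinant in (3.1.2) along these groups of rows and apply (3.2.2). We get
$$\tfrac12\,\mathrm{ord}_p\,Z_n\ge\sum_{c=0}^{p-1}\big(E(a_c,b_c)-\mathbf 1_{\mathcal N}(p)\,E'(a_c,b_c)\big).$$

The condition $|py-c|\le n$ says that $y$ lies in the window with centre $c/p$ and radius $n/p$. As functions of the centre, $E$ and $E'$ are step functions of size $O_\varepsilon(1)$ with a bounded number of jumps. The ten deleted points affect at most ten values of $c$. Hence
$$\tfrac12\,\mathrm{ord}_p\,Z_n\ge p\,\overline E(n/p)-\mathbf 1_{\mathcal N}(p)\,p\,\overline E{}'(n/p)-O_\varepsilon(1).$$
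By the prime number theorem,
$$\sum_{\varepsilon n<p\le24n}p\,\overline E(n/p)\log p=n^2\int_{1/24}^{1/\varepsilon}\overline E(r)\frac{dr}{r^3}+o(n^2).$$
We insert these estimates in (3.4.2), let $n\to\infty$, and then let $\varepsilon\to0$. $\square$

*Proof of Theorem 1.* By (1.2.2), iii), the sets $\mathcal N$ and $\mathcal P$ differ by a set of natural density zero. So it suffices to treat $\mathcal N$.

Only primes with $n<p\le24n$ contribute to the sum in (3.4.1), and $0\le\overline E{}'\le16$. Since $I>0$, there are $\gg n/\log n$ primes of $\mathcal N$ up to $24n$ for all large $n$. This is the first assertion.

Next, by comparison with a Riemann integral,
$$\sum_{n\ge1}n^{-3}\,p\,\overline E{}'(n/p)=\frac{I'+o(1)}p\qquad(p\to\infty).$$
Multiply the quantity in (3.4.1) by $1/n$ and sum over $n\le Y/24$. We obtain
$$I'\sum_{p\in\mathcal N,\ p\le Y}\frac{\log p}p\ge(I-o(1))\log Y.$$
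By (3.3.2) we have $I/I'>1/25$. $\square$

*Proof of Theorem 2.* By partial summation, Theorem 1 implies that $\mathcal P$ has upper natural density greater than $1/25$. So for some $m$, the primes $p\in\mathcal P$ with $\rho_{g_m,p}$ indecomposable have upper natural density greater than $1/75$. Take $f=g_m$. It has no complex multiplication by (1.2.2), ii). Assertions i) and ii) hold for every embedding by the remark at the end of 1.2, and iii) follows from the theorem of Breuil and Emerton. $\square$
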